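\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Spec}{\operatorname{Spec}}
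\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Unitarity in Quantum Cohomology]{Unitarity and Semisimplicity in the Quantum Cohomology of Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a conical symplectic resolution. Suppose that a one-parameter Poisson deformation of $Y$ has an antiholomorphic symmetry which acts trivially on the cohomology of a general fiber. Such a symmetry exists for smooth hyperk\"ahler quotients of quaternionic vector spaces, for cotangent bundles of partial flag varieties, for Slodowy varieties, and for resolved slices in the affine Grassmannian. We show that the quantum product of $Y$ satisfies a functional equation under $q \mapsto q^{-1}$, and that for unitary K\"ahler parameters it makes the equivariant cohomology of $Y$ into a commutative $C^*$-algebra. In particular, the quantum cohomology is semisimple, even if only the conical torus is retained and with no assumption on its fixed points. As an application, we prove that the big quantum cohomology of every rational homogeneous variety $G/P$ is generically semisimple, as predicted by Dubrovin's conjecture.
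\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we use the deformation theory and birational geometry of a symplectic resolution to prove a positivity theorem for its quantum cohomology.

\subsection{Motivation}

For the Springer resolution $T^*(G/B) \to \mathcal{N}$, the action of the Weyl group on cohomology extends to an action of the graded Hecke algebra on equivariant cohomology. By \cite{BMO}, quantum multiplication by a divisor is an explicit element of this algebra. These modules have a property that is not visible in their construction by convolution. When the weight $\hbar$ of the symplectic form is real and the equivariant parameters of $G$ are imaginary, they are tempered principal series, and so they are unitary. For K\"ahler parameters of absolute value one, quantum multiplication by a divisor is then a normal operator. Arguments of this kind lie behind the reality theorems of Mukhin, Tarasov, and Varchenko \cite{MTV1, MTV2}.

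Much of Springer theory survives for an arbitrary conical symplectic resolution $\pi: Y \to X$. Namikawa constructed the analogue of the Grothendieck--Springer family and related its discriminant to the birational models of $Y$ \cite{Na1, Na2}. McGerty and Nevins used this family to construct Weyl group actions \cite{MN}, and San Miguel Malaney extended the picture to partial resolutions and their algebras of Steinberg cycles \cite{SMM}. Quantum multiplication by a divisor is still given by Steinberg cycles \cite{BMO, Ok}, and it has been computed in many families, for example in \cite{MO, Su}. However, there is no general presentation of the algebra that replaces the Hecke algebra, and divisors need not generate the cohomology ring. Thus it is not clear where a positive form should come from.

The question has a concrete consequence, which is the semisimplicity of quantum cohomology. If a torus acts with isolated fixed points, then semisimplicity for generic equivariant parameters is automatic, since it already holds for the cup product. This argument says nothing when the fixed loci have positive dimension. The basic example is $T^*(G/P)$ with only the scaling action on the fibers, where the classical ring is local.

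\subsection{Outline of Results}

Let $\T = \C^*$ be the conical torus and let $A$ be a Hamiltonian torus commuting with it, which may be trivial. Let $\cY \to \A^1$ be a one-parameter deformation of $Y$ with affine general fiber, and let $\cX$ be its affinization. We call an antiholomorphic automorphism of $\cX$ a \emph{conjugation} if it is compatible with the torus actions and acts trivially on the cohomology of the fiber over $1$ (Definition \ref{Conj}). For a semisimple coadjoint orbit this is the conjugation with respect to a compact real form. In Proposition \ref{Examples} we construct conjugations for the following varieties:
\begin{itemize}
\item smooth hyperk\"ahler quotients of quaternionic vector spaces, which include Nakajima quiver varieties and hypertoric varieties;
\item the cotangent bundles $T^*(G/P)$;
\item Slodowy varieties;
\item resolved slices in the affine Grassmannian.
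\end{itemize}

A conjugation defines an involution $\sigma$ of the equivariant cohomology of $Y$. Our main result is Theorem \ref{MainThm}. It first states that the small quantum product, which is a rational function of the K\"ahler parameters $q$, satisfies
\[
\sigma(x *_q y) = \sigma(x) *_{q^{-1}} \sigma(y).
\]
Now let $\hbar$ be real and nonzero, let the parameters of $A$ be imaginary, and let $q$ be any point of the compact K\"ahler torus that is not a pole. The theorem then states that \emph{the form $(x, \sigma \bar{y})$ is positive definite and the quantum cohomology is a commutative $C^*$-algebra}. In particular it is semisimple at every such point. This includes the case where the parameters of $A$ vanish. Furthermore, every limit of these algebras has simple spectrum (Corollary \ref{Limits}).

Our main application concerns compact varieties. Dubrovin \cite{Du} conjectured that a Fano manifold has generically semisimple big quantum cohomology exactly when its derived category has a full exceptional collection. Such collections exist on every $G/P$ by \cite{SvdK}. The small quantum cohomology of $G/P$ is semisimple in the (co)minuscule cases \cite{CMP}, but not in general \cite{CP}. Semisimplicity of the big quantum cohomology was proved for isotropic Grassmannians of lines in \cite{CMMPS} and for coadjoint varieties in \cite{PS}. As far as we know, the general case was open. In Theorem \ref{Homogeneous} we prove that \emph{the big quantum cohomology of every $G/P$ is generically semisimple}.

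The proof of the main theorem has two independent parts. Positivity comes from the Hodge--Riemann relations on the projectivization of $\cX$. This use of Hodge theory at an attractive fixed point is modeled on Williamson's local Hodge theory \cite{Wi}. The functional equation comes from comparing $\cY$ with its complex conjugate, which is the birational model attached to the opposite chamber. To compare them we count sections of the bundle that defines the Seidel element \cite{Se} and the shift operators of \cite{BMO, MO, Ir}. The residue theorem bounds the dimension of any family of such sections. As a result, the count involves only finitely many degrees and does not see the exceptional locus. To make this bound apply to the virtual class we use a holomorphic version of the Hamiltonian perturbations of symplectic topology.

We do not prove that every conical symplectic resolution has a conjugation, although the hyperk\"ahler metrics on symplectic cones obtained in \cite{Od} suggest that this is so for a suitable conical action. Outside the families listed above, the existence of a conjugation is a hypothesis of the main theorem.

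\subsection{Summary}

In Section \ref{Background} we recall the facts we need about symplectic resolutions and their deformations. In Section \ref{Conjugations} we define conjugations, construct them in examples, and define $\sigma$. In Section \ref{Positivity} we prove positivity. In Section \ref{Sections} we count sections; this section applies to every conical symplectic resolution. We prove the main theorem in Section \ref{Main} and treat $G/P$ in Section \ref{GP}.

\subsection{Notation and Conventions}

Varieties are over $\C$, and cohomology has rational coefficients unless we say otherwise. A function $f$ has weight $w$ if $f(t \cdot y) = t^w f(y)$ for $t \in \T$. Curve classes lie in $H_2(Y, \Z)$ modulo torsion. The K\"ahler torus is the torus whose characters are the monomials $q^\beta$. A commutative algebra that is finite free over a domain is \emph{generically semisimple} if the discriminant of its trace form is nonzero.

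\section{Preliminaries and Background} \label{Background}

\begin{df}
A conical symplectic resolution is a projective birational map $\pi: Y \to X$ from a connected symplectic manifold $(Y, \omega)$ to a normal affine variety, together with an action of $\T$. We require that $\C[X]$ has nonnegative weights, that $\C[X]^{\T} = \C$, and that $\omega$ has weight $\ell > 0$.
\end{df}

We write $\dim Y = 2n$. Let $F := \pi^{-1}(0)$ be the fiber over the cone point and let $\Sigma$ be the singular locus of $X$. We fix a torus $A$ that acts on $Y$, commutes with $\T$, and preserves $\omega$, and we set $T := \T \times A$.

\begin{thm}[{\cite[Section 2]{Kal}}] \label{Kaledin}
The variety $X$ has finitely many symplectic leaves, and the following hold.
\begin{enumerate}
\item Let $y: W \to Y$ be a holomorphic map from a manifold such that $\pi \circ y$ takes values in a leaf $\cL$. Then $y^*\omega = (\pi \circ y)^*\omega_{\cL}$. In particular, the fibers of $\pi$ over $\cL$ have dimension at most $\frac{1}{2}\operatorname{codim} \cL$.
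\item The group $H^k(Y) \cong H^k(F)$ vanishes if $k$ is odd or $k > 2n$, and $H^{2d}(Y)$ has Hodge type $(d,d)$.
\end{enumerate}
\end{thm}

In part (1), Kaledin shows that $y^*\omega$ descends to $X$. The form it descends to is $\omega_{\cL}$ because $\pi$ is a Poisson map.

\begin{df}
A twistor deformation of $Y$ is a smooth $T$-equivariant family $\lambda: \cY \to \A^1$ with central fiber $Y$ and with a relative symplectic form that extends $\omega$. We require that $\lambda$ and this form have the same $T$-weight as $\omega$, and that $\T$ contracts $\cX := \Spec \C[\cY]$ to a point. We also require that $\tilde{\pi}: \cY \to \cX$ is projective and is an isomorphism where $\lambda \neq 0$.
\end{df}

The restriction of the universal Poisson deformation to a general line is a twistor deformation, by \cite{Na1, Na2}. We fix a twistor deformation and write $Y_c$ for its fibers. By Grauert--Riemenschneider vanishing, the central fiber of $\cX$ is $X$. The map $\tilde{\pi}$ is an isomorphism away from $\Sigma$, and it is small by Theorem \ref{Kaledin}. The family $\cY$ is topologically trivial, so $H^*(Y) \cong H^*(\cY) \cong H^*(Y_1)$.

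Let $H := H^*_T(Y) = H^*_T(\cY)$. This is a free module over $H^*_T(\pt)$. Let $\hbar \in H^2_T(\pt)$ be the weight of $\lambda$. Choose $T$-eigenvectors $f_1, \dots, f_r$, of $\T$-weights $w_i > 0$, which together with $\lambda$ generate $\C[\cX]$. Let $R$ be obtained from $H^*_T(\pt)$ by inverting $\hbar$ and the $T$-weights of the $f_i$. The equivariant cohomology of $Y \setminus F$ vanishes over $R$, so the Poincar\'e pairing
\[
(x, y) := \int_Y xy = \hbar \int_{\cY} xy
\]
is defined and perfect over $R$. We write $*$ for the small equivariant quantum product. It is commutative and associative, it has unit $1$, and it satisfies $(x * y, w) = (y, x * w)$.

By a \emph{flop} of $\cY$ we mean another twistor deformation $\cY^+$, of a resolution $Y^+$ of $X$, with the same $\cX$, $\lambda$, $\omega$, and $T$-action. Let $\Gamma \subset \cY \times_{\cX} \cY^+$ be the closure of the graph of the birational map between them.

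\begin{lemma} \label{Flop}
Convolution with $\Gamma$ is an isomorphism $H^*_T(\cY^+) \to H^*_T(\cY)$ that preserves the Poincar\'e pairing. It is the composition of the identifications of both sides with $IH^*_T(\cX)$, and it commutes with restriction to $\cX \setminus \Sigma$.
\end{lemma}

\begin{proof}
By Theorem \ref{Kaledin}, $\dim Y \times_X Y^+ \leq 2n$. So $\Gamma$ is the only component of $\cY \times_{\cX} \cY^+$ of dimension $2n+1$. For the same reason, the convolution of $\Gamma$ with its transpose, in either order, is the diagonal. Finally, $\Gamma$ induces a map between the pushforwards of the two constant sheaves, both of which are the intersection complex of $\cX$. This map is the identity over $\cX \setminus \Sigma$, so it is the identity.
\end{proof}

\section{Conjugations} \label{Conjugations}

\begin{df} \label{Conj}
A conjugation is an antiholomorphic automorphism $\kappa$ of $\cX$, induced by a conjugate-linear automorphism of $\C[\cX]$, which satisfies the following conditions.
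\begin{enumerate}
\item We have $\kappa^2 \in T$ and, for $t \in \T$ and $a \in A$,
\[
\lambda(\kappa x) = \overline{\lambda(x)}, \qquad \kappa(t x) = \bar{t}\, \kappa(x), \qquad \kappa(a x) = \bar{a}^{-1} \kappa(x).
\]
\item The restriction of $\kappa$ to $Y_1$ induces the identity on $H^*(Y_1)$.
\end{enumerate}
\end{df}

\begin{prop} \label{Examples}
The following conical symplectic resolutions have twistor deformations with a conjugation.
\begin{enumerate}
\item Quotients $\mu^{-1}(\theta\, \mathbf{i})/K$, where $K \subset Sp(N)$ is compact with hyperk\"ahler moment map $\mu$ on $\mathbb{H}^N$, and $\theta$ is a character such that $K$ acts freely on $\mu^{-1}(\theta\, \mathbf{i})$.
\item Cotangent bundles $T^*(G/P)$, with $\T$ scaling the fibers.
\item Slodowy varieties, that is, preimages of Slodowy slices under the Springer resolution, with the Kazhdan action.
\item Resolved slices in the affine Grassmannian, attached to minuscule coweights $\varpi_1, \dots, \varpi_N$ and a dominant coweight $\nu \leq \sum \varpi_i$.
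\end{enumerate}
\end{prop}

\begin{proof}
In each case $\cY$ maps projectively to a natural affine family, and $\cX$ is the normalization of the closure of the locus $\lambda \neq 0$ in that family. So it is enough to define $\kappa$ on the affine family. Condition (1) will be clear from the formula for $\kappa$.

(1) Here $\mu(x) \in \mathfrak{k}^* \otimes \operatorname{Im} \mathbb{H}$ is given by $\xi \mapsto x^* \xi x$, the complex structure is right multiplication by $\mathbf{i}$, and $\mu = \mu_{\R}\mathbf{i} + \mathbf{j}\mu_{\C}$. The torus $\T$ acts by scalars, and $A$ is the complexification of a torus in the centralizer of $K$ in $Sp(N)$. For a unit quaternion $g$ we have $\mu(xg) = \bar{g}\mu(x)g$. Thus $K$ acts freely on $\mu^{-1}(\theta\zeta)$ for every nonzero $\zeta \in \operatorname{Im}\mathbb{H}$, and $\cY := \mu_{\C}^{-1}(\C\theta)/\!/_\theta K_{\C}$ is a twistor deformation with $Y_1 = \mu^{-1}(\theta\,\mathbf{j})/K$. Let $\kappa$ be right multiplication by $\mathbf{j}$. Right multiplication by $e^{s\mathbf{j}}$ preserves $\mu^{-1}(\theta\,\mathbf{j})$, so $\kappa$ is isotopic to the identity on $Y_1$.

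(2) Let $K \subset G$ be a maximal compact subgroup, and let $c$ be the conjugation of $\mathfrak{g}$ that fixes $\mathfrak{k}$. Let $A$ be the complexification of a torus in $K$. Choose $\theta \in \mathfrak{k}$ whose centralizer is a Levi subgroup of $P$, and let $\mathfrak{n}$ be the nilradical of $\mathfrak{p}$. Then $\cY := G \times_P (\C\theta + \mathfrak{n})$ maps to $\mathfrak{g} \times \A^1$, and $Y_1 = G \cdot \theta$. Let $\kappa(x, \lambda) = (c(x), \bar{\lambda})$. This map fixes the orbit $K \cdot \theta$ pointwise, and that orbit is a deformation retract of $Y_1$.

(3) Keep the notation of (2) with $P = B$. Let $\rho: SU(2) \to K$ define the slice $\cS$, and take the compact form of $A$ in the centralizer of $\rho$ in $K$. We restrict the family in (2) to $\cS$, so that $Y_1 = \cS \cap G \cdot \theta$. By \cite{Kr, Bi}, $Y_1$ is the moduli space of solutions $(T_0, \dots, T_3)$ of Nahm's equations on $(0, \infty)$ with a pole of type $\rho$ at $0$, such that $(T_1, T_2, T_3)$ tends to a conjugate of $(0, \theta, 0)$. A solution corresponds to the normal form of the pair $(T_0 + iT_1, T_2 + iT_3)$ under the complex gauge group.

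A one-parameter group acts on this moduli space by rotating $(T_1, T_3)$ and conjugating by the corresponding element of $\rho(SU(2))$. Let $g \in \rho(SU(2))$ correspond to the half-turn. The half-turn applies $\Ad(g) \circ c$ to the above pair. This map fixes the $\mathfrak{sl}_2$-triple, so it preserves $\cS$ and the normal form. Hence $\kappa := \Ad(g) \circ c$ is isotopic to the identity on $Y_1$. Its square is the action of $-1 \in \T$.

(4) We take the Beilinson--Drinfeld deformation with poles at $\lambda\theta_1, \dots, \lambda\theta_N$, where the $\theta_i$ are distinct real numbers \cite{KWWY}. Let $A \subset G$ be a maximal torus and let $N^\pm$ be opposite maximal unipotent subgroups. By \cite[Section 2]{BFN}, the points of the affine family are the elements
\[
g(z) \in N^+_1[[z^{-1}]] \cdot A_1[[z^{-1}]]\, z^\nu \cdot N^-_1[[z^{-1}]]
\]
that are rational in $z$ and have the prescribed poles. The torus $A$ acts by conjugation, and we let $t \in \T$ act by $g(z) \mapsto t^\nu g(t^{-2}z) t^\nu$. Set $(\kappa g)(z) = g(\bar{z})^*$, where $*$ is the adjoint with respect to a compact form that is compatible with $A$.

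The $A$-fixed points of $Y_1$ are products $\prod (z - \theta_i)^{\nu_i}$, and each of them is fixed by $\kappa$. Since $\kappa$ commutes with the compact form of $A$ and $H^*_A(Y_1)$ embeds in $H^*_A(Y_1^A)$, it acts trivially on $H^*_A(Y_1)$. This ring surjects onto $H^*(Y_1)$.
\end{proof}

Let $\kappa$ be a conjugation. Let $\cY^+$ be the complex conjugate variety of $\cY$, mapped to $\cX$ by $\kappa \circ \tilde{\pi}$, and let $T$ act so that this map is equivariant. The varieties $\cY$ and $\cY^+$ are isomorphic in codimension one, so $\omega$ extends to a relative symplectic form on $\cY^+$. Thus $\cY^+$ is a flop of $\cY$.

The underlying spaces of $\cY$ and $\cY^+$ are the same. Let $\iota: H^*_T(\cY) \to H^*_T(\cY^+)$ be $(-1)^d$ times the resulting identification in degree $2d$. With this sign, $\iota$ takes the class of an invariant subvariety to the class of its conjugate. It is therefore compatible with integrals and with Gromov--Witten invariants. We define
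\[
\sigma := \Gamma \circ \iota: H \to H.
\]
We also write $\sigma$ for the automorphism of $R$ that fixes $\hbar$ and negates the characters of $A$.

\begin{lemma} \label{Sigma}
The map $\sigma$ is a graded involution of $H$ which is semilinear over $H^*_T(\pt)$. It satisfies $(\sigma x, \sigma y) = \sigma(x, y)$, and it induces multiplication by $(-1)^d$ on $H^{2d}(Y)$.
\end{lemma}

\begin{proof}
By Lemma \ref{Flop}, $\sigma$ is $(-1)^d$ times the automorphism of $IH^{2d}_T(\cX)$ induced by $\kappa$. On the maximal compact subgroup of $T$, the map $\kappa$ inverts the factor in $\T$ and fixes the factor in $A$. This gives semilinearity. We have $\sigma^2 = 1$ because $\kappa^2$ lies in the connected group $T$. Both $\iota$ and $\Gamma$ are compatible with the pairing. The last statement follows from Definition \ref{Conj}(2) by restricting to $Y_1$.
\end{proof}

\section{Positivity} \label{Positivity}

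Let $\Xi \subset \operatorname{Lie} T$ be the set of points at which $\hbar$ is real and nonzero and every character of $A$ is imaginary. The weights of the $f_i$ have nonzero real part on $\Xi$, so every $\xi \in \Xi$ defines a homomorphism $R \to \C$. Let $H_\xi$ be the corresponding specialization of $H$.

For $x \in H \otimes_{\Q} \C$, set $x^\dagger := \sigma(\bar{x})$. This antilinear involution preserves the ideal of $\xi$, so it acts on $H_\xi$. By Lemma \ref{Sigma},
\[
\langle x, y \rangle := (x, y^\dagger)
\]
is a nondegenerate Hermitian form on $H_\xi$.

\begin{prop} \label{Pos}
The form $\langle \ , \ \rangle$ is positive definite for every $\xi \in \Xi$.
\end{prop}

\begin{proof}
The signature is locally constant on $\Xi$, so we may set the parameters of $A$ to zero and work $\T$-equivariantly. Consider
\[
\cQ := [(\cY \setminus F)/\T] \longrightarrow Z := \Proj \C[\cX].
\]
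The stack $\cQ$ is smooth and proper of dimension $2n$, and its coarse space maps to $Z$ by a small projective birational map. Thus $H^*(\cQ) = IH^*(Z)$, compatibly with Hodge structures and, up to a positive constant, with the intersection pairings. The class $\hbar$ restricts to the pullback of an ample class on $Z$.

Since $F$ has codimension at least $n+1$ in $\cY$, the restriction map $H^{2d}_{\T}(\cY) \to H^{2d}(\cQ)$ is an isomorphism for $d \leq n$. By Theorem \ref{Kaledin}(2), these groups have type $(d,d)$. For $c \in H^{4n}_{\T}(\cY)$, the localization formula gives $\int_{\cY} c = \ell \hbar^{-1} \int_{\cQ} c$. Therefore
\[
\hbar^{2n-2d} (x, y) = \ell \int_{\cQ} \hbar^{2n-2d} xy \qquad \text{for } x, y \in H^{2d}_{\T}(\cY),\ d \leq n.
\]
The right side is the Lefschetz form on $IH^{2d}(Z)$.

Let $P^d \subset H^{2d}_{\T}(\cY)$ be the orthogonal complement of $\hbar H^{2d-2}_{\T}(\cY)$. We apply the hard Lefschetz theorem and the Hodge--Riemann relations for intersection cohomology \cite{Sa, dCM}. They state that $P^d$ is a complement to this subspace, and that the Lefschetz form is definite of sign $(-1)^d$ on $P^d$. In particular $P^d$ maps isomorphically onto $H^{2d}(Y)$. As $H^*(Y)$ vanishes above degree $2n$, the space $H_\xi$ is the orthogonal direct sum of $P^0_{\C}, \dots, P^n_{\C}$.

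The involution $\sigma$ preserves the grading, the class $\hbar$, and the pairing, so it preserves $P^d$. By Lemma \ref{Sigma} it acts on $P^d$ by $(-1)^d$. Hence $(x, \sigma x) > 0$ for every nonzero real $x \in P^d$.
\end{proof}

\section{Counting Sections} \label{Sections}

No conjugation is needed in this section.

\subsection{The Seidel Forms}

Let $z$ be a coordinate on $\PP^1$. Let $\cE \to \PP^1$ be the $\cY$-bundle whose sections are the maps $s: \A^1 \to \cY$ for which $z^{-1} \cdot s(z)$ is regular at $\infty$. Let $E \subset \cE$ be the corresponding $Y$-bundle. The torus $T$ acts on the fibers. If $f$ has weight $w$, then $f \circ s$ is a polynomial of degree at most $w$. Thus a section determines points of
\[
V := H^0(\PP^1, \cO(\ell)) \qquad \text{and} \qquad \mathsf{H} := \bigoplus_i H^0(\PP^1, \cO(w_i))
\]
by evaluating $\lambda$ and the $f_i$. The relative symplectic form on $\cE$ takes values in $\cO(\ell)$.

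A stable map of degree one over $\PP^1$ defines a linear form $\beta$ on $H^2_{\T}(\cY)$ with $\beta(\hbar) = \ell$. We call these forms section classes. Any two of them differ by a curve class, and we fix one section class $\beta_0$.

Let $m \in \{2, 3\}$, and fix distinct real points $p_1, \dots, p_m$ with $|p_i| < 1/2$. Let $M_\beta$ be the moduli space of genus zero stable maps to $E$ in the class $\beta$, with $m$ marked points lying over the $p_i$. The vertical tangent bundle has degree $n\ell$ on any section class, so the virtual dimension is $n(\ell + 2)$. We define
\[
B_{m, \beta}(x_1, \dots, x_m) := \int_{[M_\beta]^{\vir}} \prod_i \ev_i^* x_i, \qquad B_m := \sum_\beta q^{\beta - \beta_0} B_{m, \beta}.
\]
The map $M_\beta \to \mathsf{H}$ is proper, so $e_T(\mathsf{H}) B_{m,\beta}$ takes values in $H^*_T(\pt)$. Thus $B_m$ takes values in the ring $R((q))$ obtained from the Novikov ring over $R$ by inverting monomials.

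\begin{lemma} \label{Seidel}
The form $B_2$ is perfect over $R((q))$, and $B_3(x, y, w) = B_2(x * y, w)$.
\end{lemma}

\begin{proof}
We have $B_2(x, y) = (Sx, y)$, where $S$ is the shift operator of the cocharacter $\T$ with the loop rotation parameter set to zero. Up to a monomial in $q$, its inverse is the operator of the opposite cocharacter \cite[Section 8]{MO}, \cite[Section 3]{Ir}. That operator is defined without localization, because its moduli spaces are proper. The second statement follows from the splitting axiom by letting $p_1$ and $p_2$ collide.
\end{proof}

\subsection{Hamiltonian Perturbation}

Spaces of sections can have excess dimension. This already happens for resolutions of Kleinian singularities of type $A$. We therefore deform the transition function of $\cE$.

Let $U$ be the vector space with coordinates $v_{ib}$, where $1 \leq i \leq r$ and $1 \leq b \leq w_i$. Set
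\[
h_{v,z} := \sum_{i,b} v_{ib}\, z^{-b} f_i,
\]
and let $T$ act on $U$ so that $h$ has the same weight as $\omega$. Let $\Phi_{v,z}$ be the time-one flow of the fiberwise Hamiltonian vector field $\zeta$ defined by $\omega(\zeta, \cdot) = dh_{v,z}$. For small $v$, it is defined near $F$ and for all $z$ in the annulus $1/2 < |z| < 2$. It descends to $\cX$, where it preserves $\lambda$ and the symplectic leaves. We lift the Hamiltonian derivations of the $f_i$ to homogeneous derivations of the polynomial ring on the $f_i$ and $\lambda$. This extends $\Phi$ to the ambient affine space of $\cX$.

Write $\Phi_{v,z}^{u}$ for the flow at time $u$, and put
\[
K_{ib} := \int_0^1 z^{-b} f_i \circ \Phi^u_{v,z}\, du.
\]
For fixed $z$ and $c$, Cartan's formula gives the following identity of $2$-forms on $U \times Y_c$:
\begin{equation} \label{Cartan}
\Phi^*\omega = \omega + \sum_{i,b} dv_{ib} \wedge dK_{ib}.
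\end{equation}
Indeed, the Lie derivative of $\omega$ along $\zeta$ on this product is $\sum dv_{ib} \wedge d(z^{-b} f_i)$.

Let $\cE' \to \PP^1 \times U$ be obtained by using $\Phi$ to glue the restrictions of $\cE \times U$ to $|z| < 2$ and to $|z| > 1/2$. We treat it as a complex analytic germ along the compact $F$-bundle over $\PP^1 \times \{0\}$. A section of $\cE'$ with parameter $v$ is a pair $(s_0, s_\infty)$ such that $s_\infty(z) = \Phi_{v,z}(s_0(z))$ on the annulus.

We glue the ambient affine spaces in the same way. Let $\cR$ be the germ at $0$ of the space of pairs consisting of $v \in U$ and a section of this ambient bundle. Since $H^1(\PP^1, \cO(w)) = 0$ for $w \geq 0$, the germ $\cR$ is smooth with tangent space $U \oplus V \oplus \mathsf{H}$.

Let $M'_\beta$ be the analogue of $M_\beta$ for the fibers of $\cE' \to U$. Vertical components of a stable map are contracted in the ambient bundle, so there is a map
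\[
\rho: M'_\beta \to \cR \times \cY^m.
\]
The projection to $\cR$ is proper by Gromov compactness, since a K\"ahler form on $\cE$ tames the nearby complex structures. The space $M'_\beta$ has a perfect obstruction theory relative to $U \times V$, and its fiber over the origin of $U \times V$ is the germ of $M_\beta$. Its virtual dimension is
\[
\delta := n(\ell + 2) + \dim U + \dim V.
\]

We use virtual classes in the analytic category. The construction of \cite{BF} needs normal cones of local embeddings, a two-term resolution of the obstruction theory by vector bundles, and deformation to the normal cone. All three are available for stable maps to complex manifolds. It produces classes in Borel--Moore homology that commute with base change and agree with the algebraic classes; compare \cite{Si, Pa}. The torus $T$ acts on all of our germs, and equivariant classes are defined by twisting the germs over products of projective spaces.

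Let $0^!$ be the refined Gysin map for the origin of $\cR$. By base change,
\begin{equation} \label{Gysin}
e_T(\mathsf{H})\, B_{m,\beta}(x_1, \dots, x_m) = \int_{F^m} (x_1 \times \dots \times x_m) \cap 0^! \rho_*[M'_\beta]^{\vir}.
\end{equation}

Finally, the same flows act on any flop $\cY^+$. Thus $\cR$ is the same for $\cY$ and $\cY^+$.

\subsection{The Dimension Estimate}

Let $D$ be an effective divisor of degree $\ell + 2$ on $\PP^1$, and let $P_D(z)$ be a polynomial of degree at most $\ell + 2$ that defines it. Choose a circle $C$ in the annulus, centered at $0$, that misses $D$. We define holomorphic functions on $\cR$ by
\[
\phi_{ib} := \frac{1}{2\pi\sqrt{-1}} \oint_C K_{ib}(v, s_0(z))\, \frac{dz}{P_D(z)}.
\]
Let $s|_D$ be the restriction of a section to the subscheme $D$. It is computed using $s_0$ inside $C$ and $s_\infty$ outside $C$.

\begin{lemma} \label{Immersion}
There is a neighborhood of $0 \in \cR$ such that, for every $D$ and a suitable $C$, the map $(v, \lambda, s|_D, \phi)$ is an immersion on this neighborhood.
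\end{lemma}

\begin{proof}
A vector in the kernel of the differential at $0$ is a tuple of polynomials $P_D Q_i \in H^0(\cO(w_i))$, with $\deg Q_i \leq w_i - \ell - 2$. On this vector, $d\phi_{ib}$ is the coefficient of $z^{b-1}$ in $Q_i$. So the kernel is zero. For fixed $C$ the map depends holomorphically on $D$, and the space of divisors is compact. Thus one neighborhood works for all $D$.
\end{proof}

We call a section \emph{good} if it lies in the $\cX$-bundle and avoids $\Sigma$, and we call it \emph{bad} if it meets $\Sigma$. Let $N$ be one of the moduli spaces $M'_\beta$, formed either for $\cY$ or for a flop. Define
\[
\cZ(N) := \{(s, y_1, \dots, y_m) \in \cR \times \cY^m \mid s \text{ is in the image of } N,\ \tilde{\pi}(y_i) = s(p_i)\}.
\]

\begin{prop} \label{Dimension}
The closed analytic subset of $\cZ(N)$ on which $s$ is bad has dimension less than $\delta$.
\end{prop}

\begin{proof}
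We divide the proof into three steps.

\textbf{1} (\textit{The residue theorem}): Let $W'$ be a connected manifold that maps to the bad locus of $N \times_{\cX^m} \cY^m$. It is enough to show that the map $W' \to \cR \times \cY^m$ has rank less than $\delta$. We may shrink $W'$ around a general point. So we may assume that $W' \to V$ has constant rank, and that the horizontal components of the stable maps form a holomorphic family of sections $(s_0, s_\infty)$. Let $W$ be a general fiber of $W' \to V$.

For each $z$, let $\Omega_0(z)$ and $\Omega_\infty(z)$ be the pullbacks to $W$ of the symplectic form under $s_0(z)$ and $s_\infty(z)$. They depend holomorphically on $z$, and $\Omega_\infty(z) = O(z^\ell)$ at infinity. On the annulus, \eqref{Cartan} gives
\[
\Omega_\infty(z) - \Omega_0(z) = \sum dv_{ib} \wedge dK_{ib}.
\]
Let $D$ be reduced. We multiply by $dz/P_D$ and integrate over $C$. By the residue theorem,
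\begin{equation} \label{Residue}
\sum_{i,b} dv_{ib} \wedge d\phi_{ib} + \sum_{p \in D} c_p\, \Omega(p) = 0
\end{equation}
on $W$, where the $c_p$ are nonzero constants and $\Omega(p)$ is computed in the chart containing $p$.

\textbf{2} (\textit{A bound on the rank}): For each $p \in D$ we choose a symplectic manifold $L_p$ and a map $W \to L_p$. If $p = p_i$ is a marked point, we take $L_p = Y_{\lambda(p)}$ and the map $y_i$. Otherwise we shrink $W$ so that $s(p)$ stays in one symplectic leaf of the fiber of $\cX$, and we take $L_p$ to be that leaf. In both cases the symplectic form of $L_p$ pulls back to $\Omega(p)$, by Theorem \ref{Kaledin}(1).

Thus \eqref{Residue} says that the map
\[
W \longrightarrow T^*U \times \prod_{p \in D} L_p,
\]
whose first component is $(v, \phi)$, pulls back a symplectic form to zero. Its rank is therefore at most
\begin{equation} \label{Rank}
\dim U + \frac{1}{2}\sum_{p \in D} \dim L_p \ \leq\ \dim U + n(\ell + 2).
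\end{equation}
Suppose that $\lambda(p_i) \neq 0$ for each marked point $p_i \notin D$, so that $y_i$ is determined by $s$. By Lemma \ref{Immersion}, a tangent vector killed by the above map is also killed by $W \to \cR \times \cY^m$. So the left side of \eqref{Rank} bounds the rank of the latter map as well.

\textbf{3} (\textit{Choice of the divisor}): First suppose that $W' \to V$ has rank less than $\dim V$. Since $m \leq 3 \leq \ell + 2$, we can choose $D$ to contain all of the marked points. Then the rank on $W'$ is at most $(\dim V - 1) + \dim U + n(\ell+2) = \delta - 1$.

Otherwise $W$ lies over a polynomial $\lambda$ that does not vanish at any marked point. Each section meets $\Sigma$ over one of the finitely many zeros of $\lambda$. After shrinking $W$, they all do so over the same zero $p$. We choose $D$ to contain $p$. Then $L_p$ is a leaf in $\Sigma$, so the inequality in \eqref{Rank} is strict. Again the rank on $W'$ is less than $\delta$.
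\end{proof}

\subsection{Finiteness and Invariance}

\begin{thm} \label{Count}
Let $m \in \{2, 3\}$.
\begin{enumerate}
\item The series $B_m$ is a Laurent polynomial in $q$.
\item Let $\cY^+$ be a flop, and identify its section classes with those of $\cY$ by means of $\Gamma$. Then
\[
B^+_{m,\beta}(x_1, \dots, x_m) = B_{m,\beta}(\Gamma x_1, \dots, \Gamma x_m).
\]
\end{enumerate}
\end{thm}

\begin{proof}
A good section lifts uniquely to $\cE'$, and this lift is the only stable map lying over it. The class of the lift is locally constant on the good locus. That locus is the difference of two analytic germs in $\cR$, so it has finitely many connected components near $0$. Thus, for all but finitely many $\beta$, every point of $\cZ(M'_\beta)$ is bad. For these $\beta$, Proposition \ref{Dimension} shows that $\rho_*[M'_\beta]^{\vir}$ is a class of dimension $\delta$ on a space of smaller dimension. So it vanishes, and $B_{m,\beta} = 0$ by \eqref{Gysin}. This proves (1).

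For (2), let $N$ and $N^+$ be the spaces $M'_\beta$ for $\cY$ and $\cY^+$. Let $c$ and $c^+$ be the pushforwards of their virtual classes to $\cR \times \cY^m$ and $\cR \times (\cY^+)^m$. Convolving $c^+$ with $\Gamma$ in each of the $m$ factors gives a class $\Gamma c^+$. Both $c$ and $\Gamma c^+$ lie in the equivariant Borel--Moore homology of $\cZ(N) \cup \cZ(N^+)$, in dimension $\delta$.

Along a good section, the bundles formed from $\cY$ and $\cY^+$ coincide. By Lemma \ref{Flop} the section has the same class in both. So $N$ and $N^+$ agree over the good locus, together with their obstruction theories, and $\Gamma$ restricts to the diagonal there. Hence $c - \Gamma c^+$ comes from the bad locus, and it is zero by Proposition \ref{Dimension}. Convolution commutes with $0^!$, and the transpose of $\Gamma$ is its inverse. So (2) follows from \eqref{Gysin}.
\end{proof}

\section{Main Theorem} \label{Main}

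\begin{thm}[Main Theorem] \label{MainThm}
Let $Y$ be a conical symplectic resolution that has a twistor deformation with a conjugation.
\begin{enumerate}
\item The quantum product is a rational function of $q$, and
\[
\sigma(x *_q y) = \sigma(x) *_{q^{-1}} \sigma(y).
\]
\item Let $\xi \in \Xi$. The specialization of the product to $H_\xi$ is also a rational function of $q$. Let $q$ be a point of the maximal compact subgroup of the K\"ahler torus at which it is regular. Then $\dagger$ is an antilinear automorphism of $(H_\xi, *_q)$, and
\[
\langle x *_q y, w \rangle = \langle y, x^\dagger *_q w \rangle
\]
for the positive definite form $\langle \ , \ \rangle$. In particular, $(H_\xi, *_q)$ is a commutative $C^*$-algebra, and so it is semisimple.
\item The $\T$-equivariant small quantum cohomology of $Y$ is generically semisimple, and so is the $T$-equivariant one.
\end{enumerate}
\end{thm}

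\begin{proof}
We divide the proof into three steps.

\textbf{1} (\textit{Rationality}): By Lemma \ref{Seidel}, the product is determined by the equation $B_2(x * y, w) = B_3(x, y, w)$. By Theorem \ref{Count}(1), both forms are Laurent polynomials in $q$ over $R$. The determinant of $B_2$ is a unit in $R((q))$, so its specialization at any $\xi \in \Xi$ is a nonzero Laurent polynomial. This proves both rationality statements.

\textbf{2} (\textit{The functional equation}): Let $\cY^+$ be the conjugate flop constructed in Section \ref{Conjugations}. The marked points are real, so its moduli spaces of sections are the complex conjugates of those for $\cY$. Hence
\[
B^+_{m, \beta \circ \iota^{-1}}(\iota x_1, \dots, \iota x_m) = \sigma B_{m,\beta}(x_1, \dots, x_m).
\]
Combining this with Theorem \ref{Count}(2) and $\sigma^2 = 1$, we obtain
\[
B_{m, \beta \circ \sigma}(\sigma x_1, \dots, \sigma x_m) = \sigma B_{m,\beta}(x_1, \dots, x_m).
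\]
Since $\sigma$ acts by $-1$ on $H^2(Y)$, we have $\beta \circ \sigma - \beta_0 = \gamma - (\beta - \beta_0)$, where $\gamma := \beta_0 \circ \sigma - \beta_0$. We extend $\sigma$ to functions of $q$ by $q \mapsto q^{-1}$. Summing over $\beta$ then gives
\[
B_m(\sigma x_1, \dots, \sigma x_m) = q^\gamma\, \sigma B_m(x_1, \dots, x_m),
\]
with the same $\gamma$ for $m = 2$ and $m = 3$. Therefore
\begin{align*}
B_2(\sigma(x * y), \sigma w) &= q^\gamma\, \sigma B_2(x * y, w) = q^\gamma\, \sigma B_3(x, y, w) \\
&= B_3(\sigma x, \sigma y, \sigma w) = B_2(\sigma x * \sigma y, \sigma w).
\end{align*}
As $B_2$ is nondegenerate, this proves (1).

\textbf{3} (\textit{Unitarity}): The structure constants are rational functions with rational coefficients. At a point $(\xi, q)$ with $\xi \in \Xi$ and $q$ unitary, applying $\sigma$ to such a function conjugates its value. So (1) shows that $(x *_q y)^\dagger = x^\dagger *_q y^\dagger$ whenever $\det B_2(\xi, q) \neq 0$. These points are dense in the compact torus, so the identity holds at every unitary point where the product is regular. It follows that
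\[
\langle x * y, w \rangle = (y, x * w^\dagger) = (y, (x^\dagger * w)^\dagger) = \langle y, x^\dagger * w \rangle.
\]
By Proposition \ref{Pos}, the regular representation embeds $(H_\xi, *_q)$ as a commutative algebra of operators on a Hilbert space, and this algebra is closed under adjoints. This proves (2).

Finally, take $\xi \in \Xi$ with the parameters of $A$ equal to zero. By (2), the discriminant of the trace form is nonzero at some point $(\xi, q)$. This proves (3).
\end{proof}

\begin{Ex}
For $T^*\PP^1$, with $a$ the parameter of $A$, the quantum cohomology is generated by a divisor $u$ with the relation
\[
u^2 - a^2 = q\big((\hbar - u)^2 - a^2\big).
\]
We have $\sigma(u) = \hbar - u$. For $q = e^{\sqrt{-1}\vartheta} \neq 1$, the discriminant of the relation is $4q(\hbar^2 - 4a^2\sin^2(\vartheta/2))$. It does not vanish when $\hbar$ is real and nonzero and $a$ is imaginary, but it can vanish when $a$ is real.
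\end{Ex}

The theorem also controls the degenerations of the quantum product at its poles. Fix $\xi \in \Xi$ and let $b := \dim H_\xi$. Each unitary $q$ at which the product is regular gives a $b$-dimensional subalgebra of $\End(H_\xi)$. Let $\mathcal{B}_\xi$ be the closure of this set of subalgebras in the Grassmannian, taken in the analytic topology.

\begin{cor} \label{Limits}
Every point of $\mathcal{B}_\xi$ is a commutative algebra that acts on $H_\xi$ with simple spectrum. The joint eigenlines form an unramified covering of degree $b$ of the compact space $\mathcal{B}_\xi$.
\end{cor}

\begin{proof}
Being a unital commutative subalgebra and being stable under adjoints are closed conditions. Such a subalgebra is diagonal in some orthonormal basis. If it has dimension $b$, then it is the full diagonal algebra.
\end{proof}

\begin{rem}
The monodromy of the analogous covering for Gaudin algebras is the action of the cactus group on crystals \cite{HKRW}. Corollary \ref{Limits} produces such a monodromy action for every resolution in Proposition \ref{Examples}.
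\end{rem}

\section{Rational Homogeneous Varieties} \label{GP}

For $T^*(G/P)$, the main theorem requires no equivariance with respect to $G$. This allows us to pass to the ordinary quantum cohomology of the zero section.

\begin{thm} \label{Homogeneous}
Let $G$ be a semisimple group and let $P \subset G$ be a parabolic subgroup. Then the big quantum cohomology of $G/P$ is generically semisimple.
\end{thm}

\begin{proof}
Let $M := G/P$, and let $\T$ scale the fibers of $Y := T^*M$. By Proposition \ref{Examples}(2) and Theorem \ref{MainThm}(3), the $\T$-equivariant small quantum cohomology of $Y$ is generically semisimple. By localization, it is the quantum cohomology of $M$ twisted by the inverse equivariant Euler class of $T^*M$.

For any bundle, the inverse equivariant Euler class is $\hbar^{-\operatorname{rk}}\, \mathbf{c}$, where
\[
\mathbf{c} := \exp\Big(\sum_{k \geq 1} (-1)^k (k-1)!\, \hbar^{-k} \operatorname{ch}_k\Big).
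\]
The factor $\hbar^{-\operatorname{rk}}$ only rescales the pairing and replaces $q^\beta$ by $Q^\beta := \hbar^{c_1(M) \cdot \beta} q^\beta$. So the $\mathbf{c}$-twisted quantum cohomology of $M$, with bulk parameter $\tau = 0$, is generically semisimple over $\Q[[\hbar^{-1}]][[Q]]$.

We now use Givental's description of quantum cohomology by a Lagrangian cone \cite{Gi}. The tangent spaces $\mathcal{T}_\tau$ to the cone are modules over the polynomial ring in a variable $z$, and they are parametrized by $\tau \in H^*(M)$. For $\alpha \in H^*(M)$, the operator $z\partial_\alpha$ preserves sections of this family. Up to sign, it acts on $\mathcal{T}_\tau/z\mathcal{T}_\tau \cong H^*(M)$ as quantum multiplication by $\alpha$ at the point $\tau$. The same description holds for the twisted theory.

By the quantum Riemann--Roch theorem \cite[Theorem 1]{CoG}, the twisted cone is the image of the untwisted cone under multiplication by a class $\Delta \in H^*(M)((z))[[\hbar^{-1}]]$. This class is independent of $\tau$, and $\Delta \equiv 1$ modulo $\hbar^{-1}$. Thus $\Delta^{-1}$ takes the twisted tangent space at $\tau$ to the untwisted tangent space at a point $\tilde{\tau}(\tau)$. The map $\tau \mapsto \tilde{\tau}$ is the identity modulo $\hbar^{-1}$, so it is a formal change of coordinates. Since $\Delta$ commutes with $z$ and with the derivatives, it identifies the twisted algebra at $\tau$ with the untwisted algebra at $\tilde{\tau}(\tau)$.

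Hence the discriminant of the big quantum cohomology of $M$, which is a power series in $Q$ and $\tau$, is nonzero after the substitution $\tau = \tilde{\tau}(0)$. So it is not identically zero.
\end{proof}

Together with the exceptional collections constructed in \cite{SvdK}, this shows that both conditions in Dubrovin's conjectured equivalence hold for every rational homogeneous variety.

\end{document}
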